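\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\bull}{\bullet}
\newcommand{\lp}{(\!(}
\newcommand{\rp}{)\!)}
\newcommand{\mix}{\mathrm{mix}}
\DeclareMathOperator{\Aut}{Aut}
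\DeclareMathOperator{\Leg}{Leg}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\cut}{cut}

\begin{document}

\title{Modular operads and the Givental--Teleman theorem up to homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The subject of this paper is the modular operad $H_\bull(\Mbar_{g,n})$ and
its algebras, the cohomological field theories of Kontsevich and Manin
\cite{KM}. We prove that a semisimple theory carries no higher homotopy
operations, in any genus. Thus, the classification of these theories by
Givental \cite{Givental} and Teleman \cite{Teleman} holds at the level of
chains.

In genus $0$, the homotopy theory of the operad is governed by a theorem of
Getzler \cite{Getzler}: the operad $H_\bull(\Mbar_{0,n})$ is Koszul, and its
dual is built from the homology of the open moduli spaces $\CM_{0,n}$. Part
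of this picture persists in every genus. The $p$th syzygies of the modular
operad in homological degree $w$ (generators for $p=0$, relations for $p=1$,
and so on) are dual to
\begin{equation} \label{syzygies}
\gr^W_w H^{w+p}_c(\CM_{g,n}) .
\end{equation}
For $g=0$, purity of the mixed Hodge structure forces $w=2(n-3-p)$. Getzler
asked how much of his work extends to higher genus, and pointed to the
failure of purity as the obstacle. The groups \eqref{syzygies} are now known
to contain cusp forms and the cohomology of Kontsevich's graph complex
\cite{CGP}, and a new relation among tautological classes has just been
found in genus $2$ \cite{CKPPPS}.

These groups control the homotopy theory of algebras. A cohomological field
theory $\Om$ on a vector space $V$ has deformation cohomology groups
$D^p(\Om)$, $p\ge0$, assembled from the groups \eqref{syzygies} for all $g$,
$w$ and $n\ge1$ by means of a differential depending on $\Om$. The group
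$D^0(\Om)$ consists of the first order deformations. The higher groups
contain the obstructions, and the Massey products of any theory defined on
chains which induces $\Om$ on homology. If $\Om=0$, the differential
vanishes, and nothing cancels.

We show that at the opposite extreme, all of the syzygies of positive order
cancel. Recall that $\Om_{0,3}$ defines a commutative associative product on
$V$, and that $\Om$ is called semisimple if this algebra is a product of
copies of the ground field.

\begin{introthm} \label{vanishing}
If $\Om$ is semisimple, then $D^p(\Om)=0$ for all $p>0$.
\end{introthm}

One half of the proof applies to theories which need not be semisimple.

\begin{introthm} \label{additivity}
Let $\Om'$ and $\Om''$ be cohomological field theories, and suppose that the
algebra of $\Om'$ has a unit. Then
$D^p(\Om'\oplus\Om'')\cong D^p(\Om')\oplus D^p(\Om'')$ for all $p>0$.
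\end{introthm}

Following Dotsenko, Shadrin, Vaintrob and Vallette \cite{DSVV}, we call an
algebra over the cobar-bar resolution of $H_\bull(\Mbar)$ a homotopy
cohomological field theory. By \cite{GNPR}, this resolution is also a model
for the singular chains on $\Mbar$, so this is the structure expected of
Gromov--Witten theory before one passes to homology.

\begin{introthm} \label{formality}
\textup{(1)} A homotopy cohomological field theory whose underlying theory
$\Om$ is semisimple is homotopic to $\Om$. Hence homotopy classes of
semisimple homotopy theories are in bijection with semisimple cohomological
field theories.

\noindent\textup{(2)} A homotopy cohomological field theory whose underlying
theory is a direct sum as in Theorem \ref{additivity} is homotopic to a
direct sum of homotopy theories.
\end{introthm}

Teleman's theorem determines $D^0(\Om)$ for semisimple $\Om$; it is a
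statement about cohomology classes, and gives no information on the higher
groups. Two earlier works concern the case in which $V$ has rank one.
Khoroshkin, Willwacher and \v{Z}ivkovi\'c \cite{KWZ} showed that the
cohomology of Kontsevich's graph complex cancels under a differential which
raises the genus; this is the weight $0$ prototype of Theorem
\ref{vanishing}. Steinebrunner \cite{Steinebrunner} has announced an
obstruction theory for two-dimensional topological field theories, which for
invertible theories gives a genus filtration of the Madsen--Tillmann
spectrum. This is a counterpart for smooth surfaces of our Section
\ref{rank-one}. Our proofs do not use either result.

In rank one, we adapt an idea of Teleman's, which is to introduce a component
of large genus and stratify the moduli space around it. The theorem of Madsen
and Weiss \cite{MW} then reduces the calculation to the Koszul complex of
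Givental's equation $R(x)R(-x)=1$. Theorem \ref{additivity} rests instead on
the contractibility of the space of finite subsets of a curve, familiar from
the work of Beilinson and Drinfeld \cite{BD}.

The vanishing of the higher groups also has a consequence for ordinary
cohomology classes. To identify a theory in cohomological degree $k$,
Teleman's argument needs it to be defined in a genus for which $k$ is in the
stable range, that is, at least about $3k/2$. We find that genus $k/2$ is
enough.

\begin{introthm} \label{truncated}
Let $\Om_{g,n}$ be a semisimple cohomological field theory defined only for
$g\le G$. In cohomological degrees at most $2G$, it agrees with a theory
defined in all genera, obtained from its degree $0$ part by Givental's
$R$-matrices and translations. In particular, it is tautological in these
degrees.
\end{introthm}

We do not calculate the individual groups \eqref{syzygies}, and so we do not
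obtain a presentation of the modular operad. Nor do we classify theories
whose algebra is local and not a field; as Pandharipande and Zvonkine
\cite{PZ} have shown, theories which are not semisimple may take
non-tautological values.

\section{Graphs and modular operads}

This section fixes our notation; the general theory is in \cite{GK}. We work
over an algebraically closed field $K$ of characteristic zero, and all chains
and homology groups have coefficients in $K$. Signs given by the Koszul rule
are suppressed.

\subsection{Graphs}
By a graph we mean a stable graph, not necessarily connected, \emph{each of
whose components has at least one leg}. A vertex $v$ has a genus $g(v)$ and a
valence $n(v)$, with $2g(v)-2+n(v)>0$. The sum of these positive integers is
the \emph{size} of the graph. Legs are unlabelled unless we say otherwise, so
automorphisms may permute them. Denote by $\det(\Gamma)$ the top exterior
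power of the vector space spanned by the edges of $\Gamma$, with each edge in
degree $1$.

Our modular operads take values in non-negatively graded chain complexes. If
$\sP$ is one, let $\sP\lp\Gamma\rp=\bigotimes_v\sP\lp g(v),n(v)\rp$. The
\emph{bar construction} is
$$
\BB\sP\lp g,n\rp = \bigoplus_\Gamma
\bigl(\det(\Gamma)\otimes\sP\lp\Gamma\rp\bigr)_{\Aut(\Gamma)} ,
$$
summed over connected graphs of genus $g$ with $n$ labelled legs. Its
differential is the sum of the differential $\delta$ of $\sP$ and the
contractions of the edges.

\subsection{The representation algebra}
Let $V$ be a finite dimensional $\Z/2$-graded vector space with an even
non-degenerate symmetric form $\eta$, and let $\eta^{-1}\in V\otimes V$ be the
inverse form. Set
$$
\CA(\sP,V) = \bigoplus_\Gamma \bigl( \det(\Gamma)\otimes\sP\lp\Gamma\rp
\otimes V^{\otimes\Leg(\Gamma)} \bigr)_{\Aut(\Gamma)} ,
$$
where the sum is now over all graphs, including the empty one. We refer to
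its elements as decorated graphs. The \emph{degree} of a decorated graph is
the number of its edges plus its degree in $\sP\lp\Gamma\rp$. Its parity is
the sum of its degree and the parities of the vectors on its legs.

For an edge $e$, let $\con_e$ be the contraction of $e$, using composition in
$\sP$. Let $\cut_e$ be the operation which replaces $e$ by two legs,
decorated by $\eta^{-1}$. Both act on $\det(\Gamma)$ by removing $e$ from the
front. Operations on distinct edges anticommute, and hence
$$
d = \delta + \sum_e (\con_e-\cut_e)
$$
is a differential. It preserves size. Under disjoint union, $\CA(\sP,V)$ is a
dg commutative algebra, freely generated as a graded algebra by the connected
graphs, that is, by
\begin{equation} \label{generators}
\bigoplus_{g\ge0,\,n\ge1} \BB\sP\lp g,n\rp\otimes_{\SS_n}V^{\otimes n} .
\end{equation}
This is the analogue for modular operads of the derived representation scheme
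of an associative algebra \cite{BKR}. Filtering by the number of edges, we
see that $\CA(-,V)$ preserves quasi-isomorphisms.

\section{The moduli spaces $\Mbar_{g,n}$}

Here we collect the facts about moduli spaces which we will need, and
calculate the stable homology of the space of irreducible curves.

\subsection{Formality} \label{GNPR}
Let $\sC$ be the modular operad of normalized singular chains on the coarse
moduli spaces $\Mbar_{g,n}$, and let $\sH$ be its homology. Guill\'en Santos,
Navarro, Pascual and Roig \cite{GNPR} prove that $\sC$ and $\sH$ are joined
by a chain of quasi-isomorphisms of modular operads. We may take the
intermediate operads to be non-negatively graded, by truncation, and the map
induced on homology to be the identity.

The following lemma is standard. Together with Deligne's weight spectral
sequence, it identifies the homology of $\BB\sH$ with the dual of
\eqref{syzygies}; see \cite[Section 2.3]{PW}.

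\begin{lemma} \label{bar}
Projection onto the graph with no edges is a quasi-isomorphism from
$\BB\sC\lp g,n\rp$ to $C_\bull(\Mbar_{g,n},\partial\Mbar_{g,n})$.
\end{lemma}
\begin{proof}
Filter both complexes by the closed sets of curves with at least a given
number of nodes, the edges of a graph being counted as nodes. A stratum
contributes to the first complex its Borel--Moore homology with coefficients
in the augmented chain complex of the simplex spanned by its nodes. This is
acyclic unless there are no nodes.
\end{proof}

\subsection{Vanishing and stability}
For $n\ge1$, we have
\begin{equation} \label{vcd}
H^k_c(\CM_{g,n}) = 0 \quad\text{if $k<2g$.}
\end{equation}
This is due to Harer \cite{Harer:vcd} for $n\ge2$. For $n=1$, the case
$k=2g-1$ is the theorem of \cite{CFP} and \cite{MSS}.

Let $\kappa_j=\pi_*(\psi_{n+1}^{j+1})$, where $\pi$ is the map which forgets
the last point of $\Mbar_{g,n+1}$; thus, $\kappa_0=2g-2+n$. The pullback of
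$\kappa_j$ by a gluing map is the sum of the classes $\kappa_j$ of the
vertices. By the theorems of Harer \cite{Harer:stability}, Looijenga
\cite{Looijenga}, and Madsen and Weiss \cite{MW}, for each $k$ there is an
integer $g_0\ge2$ such that
\begin{equation} \label{stable}
K[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]\longrightarrow
H^\bull(\CM_{g,n})
\end{equation}
is an isomorphism in degrees at most $k+2$, for all $g\ge g_0$ and all $n$.

\subsection{Irreducible curves}
Fix $k$ and $g_0$ as above. For a finite set $Q$, let
$I_{h,Q}\subset\Mbar_{h,Q}$ be the open substack of irreducible curves whose
normalization has genus at least $g_0$. Gluing two points $q$ and $q'$ gives
a map
$$
\xi : I_{h,Q\sqcup\{q,q'\}} \longrightarrow I_{h+1,Q} .
$$
Let $W$ be the graded dual of $K[\psi]$, with basis $w_i$ dual to $\psi^i$.
Introduce variables $a_j$ of degree $2j$, for $j\ge1$, and $D_{ij}=D_{ji}$ of
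degree $2i+2j+2$, for $i,j\ge0$. Write $w(x)=\sum w_ix^i$ and
$D(x,y)=\sum D_{ij}x^iy^j$.

\begin{lemma} \label{irreducible}
In degrees at most $k+1$, the homology of $I_{h,Q}$ is the subspace of
$K[a_j,D_{ij}]\otimes W^{\otimes Q}$ spanned by the monomials with at most
$h-g_0$ factors $D_{ij}$. This identification is equivariant for permutations
of $Q$. Cap product with $\psi_q$ sends $w_i$ to $w_{i-1}$ in the factor
labelled by $q$, where $w_{-1}=0$, and
$$
\xi_*\bigl(u\otimes w(x)\otimes w(y)\bigr) = \bigl(1-(x+y)D(x,y)\bigr)\,u .
$$
\end{lemma}
\begin{proof}
The curves with exactly $r$ nodes, $0\le r\le h-g_0$, form a smooth stratum
of codimension $r$, the quotient of $\CM_{h-r,|Q|+2r}$ by $\SS_2\wr\SS_r$. By
\eqref{stable}, these strata have no odd cohomology in our range, so the
Gysin sequences break up into short exact sequences.

Given symmetric polynomials $f_1,\dots,f_r$ in two variables, let
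$$
[f_1,\dots,f_r] = 2^{-r}\,\xi^r_*\prod_{s=1}^r f_s(\psi_{q_s},\psi_{q'_s}) ,
$$
where $\xi^r$ glues $r$ pairs of points. The Gysin sequences show that these
classes, with their multiples by $\kappa$ and $\psi$ classes, identify the
cohomology in our range with
$$
K[\kappa_j]\otimes\operatorname{Sym}^{\le h-g_0}\bigl(K[x,y]^{\SS_2}\bigr)
\otimes K[\psi_q\mid q\in Q] .
$$
The map $\xi^*$ preserves $\kappa$ and $\psi$ classes. Setting $x=\psi_q$ and
$y=\psi_{q'}$, the excess intersection formula \cite[Appendix A]{GP} gives
$$
\xi^*[f_1,\dots,f_r] = [f_1,\dots,f_r]
-(x+y)\sum_{s=1}^r f_s(x,y)\,[f_1,\dots,\widehat{f_s},\dots,f_r] .
$$
Now dualize, letting multiplication by $D_{ij}$ be the adjoint of the
derivation of the symmetric algebra which sends $f$ to its coefficient of
$x^iy^j$.
\end{proof}

\section{Cohomological field theories}

In this section, we express field theories and their deformation complexes in
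terms of the algebra $\CA(\sH,V)$.

\subsection{Strict and homotopy theories}
A \emph{cohomological field theory} on $V$, or simply a theory, is a
collection of even, $\SS_n$-invariant elements
$$
\Om_{g,n}\in H^\bull(\Mbar_{g,n})\otimes(V^*)^{\otimes n} , \quad n\ge1 ,
$$
such that the pullback of $\Om_{g,n}$ by the gluing map of any graph with one
edge is the product of the classes at the vertices, contracted with
$\eta^{-1}$. We impose no axiom concerning forgetful maps. The part of $\Om$
of cohomological degree $0$ is again a theory, denoted by $\om$; such a theory
is called \emph{topological}. It is determined by the product on $V$ for
which $\eta(uv,w)=\om_{0,3}(u,v,w)$.

A \emph{homotopy theory} on $V$ is an even algebra homomorphism
$\CA(\sH,V)\to K$ which vanishes on the image of $d$. Evaluated on the
generators \eqref{generators}, this condition is the Maurer--Cartan equation
for an algebra over the cobar-bar resolution of $\sH$. On graphs with one
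edge, it says precisely that the restriction of the homomorphism to graphs
without edges is a theory, the \emph{underlying} theory. Conversely, we view
a theory as a homotopy theory which vanishes on all graphs with edges.

A \emph{homotopy} is a morphism of $\Z/2$-graded dg algebras from
$\CA(\sH,V)$ to the algebra $K[s,ds]$ of differential forms on the line; it
joins the homotopy theories obtained by setting $s=0$ and $s=1$. Since graphs
without edges are cycles, the underlying theory is a homotopy invariant.

\subsection{The deformation complex}
Let $\Om$ be a theory, with kernel $\mathfrak m\subset\CA(\sH,V)$, and let
$L(\Om)=\mathfrak m/\mathfrak m^2$. As a vector space, this is
\eqref{generators}. Its differential $d_\Om$ has three kinds of terms:
\begin{enumerate}
\item contraction of an edge;
\item cutting of an edge which does not separate the graph;
\item \emph{pruning}: cutting of an edge which splits off a single vertex
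without loops, followed by evaluation of $\Om$ on that vertex.
\end{enumerate}
Denote by $L_p(\Om)$ the span of the graphs with $p$ edges. The differential
lowers $p$ by one, and we define $D^p(\Om)$ to be the dual of the homology at
$L_p(\Om)$. We call the elements of $D^0(\Om)$ \emph{derivations}.

The \emph{weight} of a decorated graph is its degree in $\sH\lp\Gamma\rp$.
The differential $d_\om$ preserves weight, and $d_\Om-d_\om$ lowers it. For a
topological theory, $H_k(L(\om))$ denotes the homology in total degree $k$,
that is, weight plus number of edges.

A topological theory factors through $H_0(\Mbar)$. It therefore defines a
complex $L(\sP,\om)$ for each of the operads $\sP$ in \ref{GNPR}, and the
filtration by the number of edges shows that these complexes are all
quasi-isomorphic. This will allow us to calculate with singular chains.

\subsection{Givental's derivations}
Let $j\ge0$, and let $A$ be an endomorphism of $V$ whose adjoint is
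$(-1)^{j+1}A$. The infinitesimal form of Givental's action
\cite[Section 2]{PPZ} is the derivation
\begin{equation} \label{R}
\phi_{A,j}(v_1,\dots,v_n) = \sum_{i=1}^n\psi_i^j\,
\Om_{g,n}(\dots,Av_i,\dots)
- \sum_\Gamma \frac{1}{|\Aut(\Gamma)|}\,\xi_{\Gamma*}
\Bigl( \frac{\psi^j-(-\psi')^j}{\psi+\psi'}\,\Om_\Gamma^A \Bigr) .
\end{equation}
Here, $\Gamma$ runs over the graphs of genus $g$ with one edge and $n$
labelled legs, and $\Om^A_\Gamma$ is the product of the classes at the
vertices, contracted with $(A\otimes1)\eta^{-1}$. This derivation vanishes in
weight less than $2j$, and its part of weight $2j$ is the corresponding
derivation of $\om$. For $t\in V$, the topological theory $\om$ also has the
derivations
\begin{equation} \label{T}
\tau_{t,j}(v_1,\dots,v_n) = \kappa_j\,\om_{g,n}(tv_1,v_2,\dots,v_n) .
\end{equation}

\begin{lemma} \label{independent}
If $\om$ is a semisimple topological theory and $\tau_{t,j}+\phi_{A,j}=0$,
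then $t=0$ and $A=0$.
\end{lemma}
\begin{proof}
Let $e_1,\dots,e_r$ be the primitive idempotents of $V$, and let
$\theta_a=\eta(e_a,e_a)$. Then $\om_{g,n}(e_a,\dots,e_a)=\theta_a^{1-g}$, and
$\om_{g,n}$ vanishes on all other sequences of these idempotents. In
particular, the form $\om_{g,2}$ is non-degenerate.

If $j>0$, restrict to $\CM_{g,2}$ with $g$ large. The boundary terms vanish,
while $\kappa_j$, $\psi_1^j$ and $\psi_2^j$ are linearly independent, and the
lemma follows. If $j=0$, evaluate on $\Mbar_{0,3}$ with arguments
$(e_a,e_b,e_b)$, where $a\ne b$. This gives $\eta(Ae_a,e_b)=0$. Since $A$ is
skew-adjoint, it vanishes, and then so does $t$.
\end{proof}

\section{Direct sums}

This section contains the proof of Theorem \ref{additivity}. Let
$\Om=\Om'\oplus\Om''$ be a theory on the orthogonal sum $V=V'\oplus V''$, and
suppose that the algebra $V'$ has a unit $1$.

Call a connected graph \emph{mixed} if it has a leg decorated by $V'$ and a
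leg decorated by $V''$. A vertex can be pruned only if all of its legs lie in
one summand, and it then leaves behind a leg in the same summand. Thus, the
mixed graphs span a subcomplex, and there is an exact sequence
\begin{equation} \label{mixed}
0\longrightarrow L^\mix(\Om)\longrightarrow L(\Om)\longrightarrow
L(\Om')\oplus L(\Om'')\longrightarrow 0 .
\end{equation}

\subsection{Spaces of finite subsets}
Let $C$ be a smooth connected projective curve, and let $T'$ and
$T''\ne\emptyset$ be disjoint finite subsets of $C$. Denote by $F_n$ the
space of non-empty finite sets $S$ such that
$$
T'\subset S\subset C\setminus T'' \quad\text{and}\quad |S\setminus T'|\le n ,
$$
topologized as a quotient of $(C\setminus T'')^n$.

\begin{lemma} \label{Ran}
$H^k_c(F_n)=0$ for $k<n$.
\end{lemma}
\begin{proof}
The difference $F_m\setminus F_{m-1}$ is a smooth affine variety of dimension
$m$, so its Borel--Moore homology vanishes below degree $m$. It therefore
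suffices to prove that the direct limit of the Borel--Moore homology groups
of the spaces $F_n$ is zero.

Let $X$ be the one-point compactification of $C\setminus T''$. Write
$\Ran(X,A)$ for the space of non-empty finite subsets of $X$ containing a
finite set $A$; its homology is understood as the direct limit over the
subspaces of bounded cardinality. The limit in question is the homology of
the pair $(\Ran(X,T'),\Ran(X,T'\cup\{\infty\}))$.

Each space $\Ran(X,A)$ is acyclic, by the argument of \cite[3.4.1]{BD}.
Indeed, it is connected, and the diagonal followed by union is the identity.
A non-zero homology class $z$ of least positive degree is primitive, so that
$z=2u_*z$, where $u$ is union with any chosen element of $\Ran(X,A)$. If
$A\ne\emptyset$, choose $A$ itself; then $z=2z$, a contradiction. If
$A=\emptyset$, the map $u$ factors through a space which we have just shown
to be acyclic.
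\end{proof}

\begin{proposition} \label{mixed-bound}
The group $H_k(L^\mix(\om))$ vanishes if $k$ is odd, and has dimension at
most $\dim V'\cdot\dim V''$ if $k$ is even.
\end{proposition}
\begin{proof}
We calculate with $\sC$ in place of $\sH$. Choose a graded complement
$\bar V$ to the unit in $V'$, and call a leg \emph{free} if it is decorated
by $1$. Filter the complex by genus. Besides the differential of the bar
construction, there remains only the pruning of vertices of genus $0$, which
replaces the legs of a vertex by their product. Next, filter by the number of
legs which are not free. The prunings which remain are those of vertices of
genus $0$ with no leg in $V''$ and at most one leg in $\bar V$.

The associated graded complex is a direct sum of coinvariants of complexes
$$
N(g,T',T'')\otimes\bar V^{\otimes T'}\otimes(V'')^{\otimes T''} ,
\quad T''\ne\emptyset .
$$
Here, writing $T=T'\sqcup T''$,
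$$
N(g,T',T'') = \bigoplus_{n+|T'|\ge1} \BB\sC\lp g,|T|+n\rp_{\SS_n} ,
$$
with unstable terms omitted. Pruning a vertex applies the augmentation to the
chain which decorates it, and leaves behind its leg in $T'$ if it has one,
and a free leg otherwise.

Let $\CX_n$ be the coarse moduli space of triples $(C,T,S)$, where $C$ is a
smooth curve of genus $g$ with distinct points labelled by $T$, the set $S$
lies in $F_n$, and $(C,S\cup T'')$ is stable. Thus, $\CX_{n-1}$ is closed in
$\CX_n$, with complement $\CM_{g,|T|+n}/\SS_n$.

Consider the open set in $\Mbar_{g,|T|+n}$ of curves made up of a smooth
component of genus $g$ containing $T''$, together with rational trees each
containing at most one point of $T'$. Collapsing the trees maps this open set
properly to $\CX_n$. We obtain a continuous map from $\Mbar_{g,|T|+n}$ to the
one-point compactification $\CX_n^+$, and hence a map
$$
N(g,T',T'')\longrightarrow\varinjlim_n\tilde C_\bull(\CX_n^+) ,
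$$
which we define to be zero on graphs with edges.

This is a chain map. Only graphs with one edge need to be checked. If one
vertex can be pruned, then contraction and pruning have the same image, since
the collapsing map does not depend on the moduli of that vertex. Otherwise,
the boundary divisor of the graph is sent to the base point. Filtering by $n$
and applying Lemma \ref{bar}, we see that the map is a quasi-isomorphism.

If $2g-2+|T|>0$, the fibres of $\CX_n\to\CM_{g,T}$ are quotients of $F_n$ by
finite groups. By Lemma \ref{Ran} and the Leray spectral sequence,
$H^k_c(\CX_n)=0$ for $k<n$, and $N(g,T',T'')$ is acyclic.

There remain three cases, all with $g=0$. In each, $\CX_n$ is the quotient of
a space $Y_n$ by a proper action of $\C^\times$ with finite stabilizers.
\begin{enumerate}
\item If $|T''|=2$ and $T'=\emptyset$, then $Y_n=F_n$.
\item If $|T''|=|T'|=1$, then $Y_n$ is the complement of the point $F_0$ in
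$F_n$.
\item If $|T''|=1$ and $T'=\emptyset$, then $Y_n$ is the quotient by
translations of the complement of $F_1\cong\C$ in $F_n$.
\end{enumerate}
In degrees less than $n-2$, Lemma \ref{Ran} shows that $H^\bull_c(Y_n)$ is
zero in the first case, and is a copy of $K$ in degree $1$ in the other two.
The Gysin sequence
$$
H^k_c(Y_n)\longrightarrow H^{k-2}_c(\CX_n)\longrightarrow H^k_c(\CX_n)
\longrightarrow H^{k+1}_c(Y_n)\longrightarrow H^{k-1}_c(\CX_n)
$$
now shows that $N(0,T',T'')$ is acyclic in the first case, and that in the
other two, its homology is a copy of $K$ in each even degree $k\ge0$. These
cases contribute $\bar V\otimes V''$ and $V''$ respectively.
\end{proof}

\begin{proposition} \label{mixed-exact}
The complex $L^\mix(\Om)$ is exact at $L^\mix_p(\Om)$ for $p>0$, and its
homology at $p=0$ injects into the homology of $L(\Om)$.
\end{proposition}
\begin{proof}
A linear map $A:V''\to V'$ extends uniquely to an endomorphism of $V$ which
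exchanges the summands and has adjoint $(-1)^{j+1}A$. For $v'\in V'$ and
$v''\in V''$,
$$
\int_{\Mbar_{0,j+3}}\phi_{A,j}(v'',v',1,\dots,1)
= \eta(Av'',v')\int_{\Mbar_{0,j+3}}\psi_1^j = \eta(Av'',v') ,
$$
since each of the other terms of \eqref{R} has a vertex with arguments in
both summands. Thus, the derivations $\phi_{A,j}$ give $\dim V'\cdot\dim V''$
independent linear forms on the homology of $L^\mix(\om)$ in weight $2j$ with
$p=0$. By Proposition \ref{mixed-bound}, they form a basis of its dual, and
there is no other homology.

The filtration of $L^\mix(\Om)$ by weight is increasing, exhaustive and
bounded below, with associated graded complex $L^\mix(\om)$. Hence
$L^\mix(\Om)$ is exact for $p>0$, and the associated graded of its homology
is the homology of $L^\mix(\om)$. A non-zero class with leading term of
weight $2j$ is therefore detected by some $\phi_{A,j}$, which is a cocycle on
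all of $L(\Om)$.
\end{proof}

Theorem \ref{additivity} follows from this proposition and the long exact
sequence of \eqref{mixed}.

\section{Theories of rank one} \label{rank-one}

We now take $V=K$, with $\eta(1,1)=1$, and write $\CA=\CA(\sH,K)$. A
semisimple topological theory on $V$ has the form $\om_{g,n}=c^{2g-2+n}$,
with $c\ne0$. Since $\CA$ is graded by size, we may rescale so that $c=1$.

Let $c_k$ be the dimension of the part of degree $k$ of the polynomial ring
$$
\Lambda = K[a_1,a_2,a_3,\dots,b_1,b_3,b_5,\dots] , \quad
\deg a_j=\deg b_j=2j .
$$
Our aim is to show that $\CA$ has homology $\Lambda$ once the trivalent
vertex of genus $0$ is set equal to $1$. We begin with the algebraic part of
the argument.

\subsection{A Koszul complex}
Let $\EE$ be the free graded commutative algebra generated by the variables
$a_j$ and $D_{ij}$ of Lemma \ref{irreducible}, together with variables $R_i$
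of degree $2i$ and $\zeta_{ij}=\zeta_{ji}$ of degree $2i+2j+1$, for
$i,j\ge0$. The even generators are cycles, and in terms of generating
functions,
\begin{equation} \label{Koszul}
d\zeta(x,y) = 1-(x+y)D(x,y)-R(x)R(y) .
\end{equation}
In particular, $d\zeta_{00}=1-R_0^2$.

Let $X$ be the dg $\EE$-module which is free as a graded module on elements
$1$, $\epsilon_i$ and $\nu_i$, $i\ge0$, of degrees $0$, $2i+1$ and $2i+2$,
with
\begin{equation} \label{X}
d1=d\nu_i=0 , \quad d\epsilon_i = -\nu_{i-1}-R_i\cdot1 , \quad \nu_{-1}=0 .
\end{equation}
Let $\FF$ be the tensor product over $\EE$ of $s\ge0$ copies of $X$.

Define the \emph{length} of a monomial in $\FF$ by giving $a_j$ length $0$,
giving $R_i$, $\epsilon_i$ and $\nu_i$ length $1$, and giving $D_{ij}$ and
$\zeta_{ij}$ length $2$. The differential does not increase length, and
preserves it modulo $2$.

\begin{lemma} \label{algebra}
Let $\FF'\subset\FF$ be a dg submodule, spanned by monomials, which contains
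$R_i\FF$ for all $i$. Let $\FF'(\mu)$ be the span of those of its monomials
whose length is at most $\mu$ and congruent to $\mu$ modulo $2$. If
$\mu\ge2k+4$, then
$$
\dim H_k(\FF'(\mu)) = \begin{cases} c_k , & s=0 , \\ 0 , & s>0 . \end{cases}
$$
\end{lemma}
\begin{proof}
First, we remove the bound on length. The length of each generator other
than $R_0$ is at most twice its degree. Hence every monomial of degree at
most $k+2$ and length $\mu+2$ contains a positive power of $R_0$, even if
negative powers of $R_0$ are permitted. In these degrees,
$\FF'(\mu+2)/\FF'(\mu)$ is therefore the part of length $\mu+2$ in
$(\gr\FF)[R_0^{-1}]$, where $\gr$ refers to the filtration by length. In the
latter complex, $d\zeta_{00}=-R_0^2$, and multiplication by
$-\zeta_{00}R_0^{-2}$ is a contracting homotopy which preserves length. It
follows that $H_k(\FF'(\mu))\cong H_k(\FF'(\mu+2))$.

Next, multiplication by $\zeta_{00}$ is a contracting homotopy of $\FF/\FF'$.
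So it suffices to calculate the homology of $\FF$, separately in even and odd
length.

Suppose that $s=0$. There is a unique expansion
$\zeta(x,y)=\zeta'(xy)+(x+y)\zeta''(x,y)$ with $\zeta''$ symmetric, and the
coefficients of $\zeta'$ and $\zeta''$ form a new system of odd generators.
The differential of $\zeta''$ is the sum of $-D(x,y)$ and a series involving
only the variables $R_i$. The differentials of the coefficients of $\zeta'$
are, up to sign, the coefficients of $1-R(x)R(-x)$, namely
$$
1-R_0^2 , \qquad
-2R_0R_{2j}+(\text{a polynomial in $R_1,\dots,R_{2j-1}$}) , \quad j\ge1 .
$$
Modulo $1-R_0^2$, the other equations successively eliminate the variables
$D_{ij}$ and $R_{2j}$. Thus, $\EE$ is the Koszul complex of a regular
sequence, and
$$
H_\bull(\EE) = K[R_0]/(R_0^2-1)\otimes K[a_1,a_2,\dots,R_1,R_3,\dots] .
$$
Multiplication by $R_0$ exchanges the parts of even and odd length, so each
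has dimension $c_k$ in degree $k$.

Suppose that $s>0$. In one of the factors $X$, replace the generator
$\nu_{i-1}$ by $d\epsilon_i$, for each $i\ge1$. This splits $X$ into a
contractible module and the cone of multiplication by $R_0$ on $\EE$. But
$R_0^2$ acts as the identity on the homology of every dg $\EE$-module, and so
$\FF$ is acyclic.
\end{proof}

\subsection{Adding a large component}
Let $\rho\in\CA$ be the vertex of genus $0$ with three legs, and let $\CA_m$
be the part of $\CA$ of size $m$. Since every curve degenerates to one whose
components are all rational and trivalent, any graph of size $m$ without
edges, decorated by the class of a point, is homologous to $\rho^m$. Set
$$
\bar\CA = \CA/(\rho-1) = \varinjlim\bigl( \CA_0\xrightarrow{\rho}\CA_1
\xrightarrow{\rho}\CA_2\xrightarrow{\rho}\cdots \bigr) .
$$

\begin{proposition} \label{bound}
$\dim H_k(\bar\CA)\le c_k$.
\end{proposition}
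\begin{proof}
Write $\Mbar_\Gamma=\prod_v\Mbar_{g(v),n(v)}$. By \ref{GNPR} and the
Eilenberg--Zilber theorem, we may replace $\CA_m$ by
$$
\CC_m = \bigoplus_{\text{$\Gamma$ of size $m$}}
\bigl(\det(\Gamma)\otimes C_\bull(\Mbar_\Gamma)\bigr)_{\Aut(\Gamma)} .
$$
Here, contraction is induced by a gluing map, and cutting by the identity map
of $\Mbar_\Gamma$. Fix $k$ and $m$, take $g_0$ as in \eqref{stable}, and
choose $M>m$ with $M\ge2g_0+2k+2$. It suffices to prove that
$\rho^M:H_k(\CC_m)\to H_k(\CC_{m+M})$ has rank at most $c_k$. We do this in
four steps.

\smallskip
(1) A point of $\Mbar_\Gamma$ is a disjoint union of stable curves. Its
\emph{pieces} are the components of its normalization, marked at the original
marked points and at the branches of the nodes. Contraction and cutting do
not change the pieces.

For $\Gamma$ of size $m+M$, let $U_\Gamma\subset\Mbar_\Gamma$ be the set of
curves with a piece of genus at least $g_0$ and size at least $M$. This set
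is open. Since $M>m$, there is only one such piece; we call it \emph{large},
and the others \emph{small}. The chains on the sets $U_\Gamma$ form a
subcomplex $\CU\subset\CC_{m+M}$.

Choose a smooth curve of size $M$ with one or two marked points. Its genus is
at least $g_0$, so disjoint union with it defines a chain map $\CC_m\to\CU$.
The composite to $\CC_{m+M}$ induces $\rho^M$ on homology. It remains to
prove that $\dim H_k(\CU)\le c_k$.

\smallskip
(2) Let $\ell$ be the total number of marked points on the small pieces.
Smoothing a node with both branches on the large piece preserves $\ell$,
while smoothing any other node lowers it. Thus, $U_\Gamma$ is filtered by the
open sets $\{\ell\le l\}$, and the locus $\{\ell=l\}$ is a smooth substack,
whose normal directions are the smoothings of the nodes which meet a small
piece.

This gives a finite filtration of $\CU$. Filter each of its quotients by the
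number of edges, and let $E$ be the sum of the resulting $E^1$-complexes.
Then $\dim H_k(\CU)\le\dim H_k(E)$.

By the Thom isomorphism, $E$ is a sum over the following data:
\begin{itemize}
\item a graph $Z$ without edges, of size $z\le m$, recording the small
pieces, with set of legs $P$;
\item a finite set $Q$, the marked points of the irreducible curve whose
normalization is the large piece; the arithmetic genus $h$ of this curve is
given by $2h-2+|Q|=m+M-z$;
\item a collection of disjoint pairs in $P\sqcup Q$, each designated as an
\emph{edge} or a \emph{node}, with no node contained in $Q$.
\end{itemize}
The pairs join $Z$ and the large vertex into a graph, and we require each
component of this graph to have an unpaired point. (The graph $\Gamma$ is
recovered by contracting the nodes.) The corresponding summand of $E$ is
$$
H_\bull(\CM_Z)\otimes H_\bull(I_{h,Q}) ,
$$
where $\CM_Z$ is the product of the open moduli spaces of the vertices of
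$Z$, tensored with a line of degree $1$ for each edge and a line of degree
$2$ for each node, and taken modulo automorphisms of the data.

The differential is a sum over the edges. Cutting an edge makes its two
points unpaired. Contracting an edge contained in $Q$ applies $\xi_*$.
Contracting any other edge turns it into a node, and applies cap product with
$-\psi-\psi'$, the Euler class of the additional normal direction.

\smallskip
(3) Fix $Z$, with its legs labelled; this is harmless, since taking
coinvariants is exact. Filter the part of $E$ belonging to $Z$ by the sum of
the degree in $H_\bull(\CM_Z)$ and the number of edges contained in $P$. In
the associated graded complex, the class in $H_\bull(\CM_Z)$ and the pairs
contained in $P$ are inert. Fix them, and let $s$ be the number of remaining
points of $P$. If $Z$ is not empty, then $s>0$, since otherwise there would
be a component with no unpaired point.

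Apply Lemma \ref{irreducible}, and name the classes at the points of $Q$ as
follows:
$$
\begin{array}{ll}
R_i & \text{an unpaired point, carrying $w_i$;} \\
\zeta_{ij} & \text{an edge contained in $Q$, carrying $w_i\otimes w_j$;} \\
\epsilon_i & \text{a point joined to $P$ by an edge, carrying $w_i$;} \\
\nu_i & \text{a point joined to $P$ by a node, carrying $w_i$.}
\end{array}
$$
Each of the $s$ remaining points of $P$ gives a factor $X$, in which the
generator $1$ means that the point is unpaired. Because we take coinvariants
for permutations of $Q$, a basis of our complex, in degrees at most $k+1$, is
a set of monomials of $\FF$. The differential of $\zeta_{ij}$ is
\eqref{Koszul}, by the formula for $\xi_*$. The differential of $\epsilon_i$
is \eqref{X}, since the $\psi$ class on the small piece lowers the
filtration.

\smallskip
(4) We determine which monomials occur. The component containing the large
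vertex must have an unpaired point. (Any other component which contains one
of the $s$ points has one automatically.) This condition holds for every
monomial divisible by some $R_i$, and is preserved by the differential and by
multiplication by $\EE$. It thus defines a submodule $\FF'$ as in Lemma
\ref{algebra}.

A monomial with $r$ factors $D_{ij}$ has length $|Q|+2r$. The conditions that
$h$ be an integer and that $r\le h-g_0$ say that this length is at most
$$
\mu = m+M-z+2-2g_0 ,
$$
and is congruent to $\mu$ modulo $2$. Our complex is therefore $\FF'(\mu)$ in
degrees at most $k+1$, shifted upwards by the degree of the inert data. Since
$\mu\ge2k+4$, Lemma \ref{algebra} applies in all degrees up to $k$. It shows
that the homology in degree $k$ vanishes if $Z$ is not empty, and has
dimension $c_k$ if $Z$ is empty.
\end{proof}

\begin{proposition} \label{one}
For a semisimple topological theory $\om$ of rank one, $L(\om)$ is exact at
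$L_p(\om)$ for $p>0$, and every derivation of a given weight is of the form
$\tau_{t,j}+\phi_{A,j}$.
\end{proposition}
\begin{proof}
In rank one, a derivation is a system of classes whose pullback by any gluing
map is the sum of the classes at the vertices. The derivations \eqref{R} and
\eqref{T} are the multiples of $\kappa_j$, for $j\ge0$, and of
$\phi_j=\phi_{1,j}$, for $j$ odd. Hence
$$
\exp\Bigl(\sum_{j\ge1}a_j\kappa_j+\sum_{\text{$j$ odd}}b_j\phi_j\Bigr)
$$
is a theory with coefficients in $\Lambda$, and defines a morphism of dg
algebras $\chi:\bar\CA\to\Lambda$ which preserves degree.

By Lemma \ref{independent}, there are linear combinations of single vertices
whose images under $\chi$ are the generators of $\Lambda$, modulo
decomposable elements. They are cycles, and define a morphism
$\iota:\Lambda\to\bar\CA$ such that $\chi\iota$ is an automorphism. Thus,
$\iota$ is injective on homology, and by Proposition \ref{bound}, it is a
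quasi-isomorphism.

Both algebras are non-negatively graded and free as graded commutative
algebras, hence cofibrant. It follows that $\iota$ induces a
quasi-isomorphism of their complexes of indecomposables. For $\bar\CA$,
augmented by $\om$, this complex is $L(\om)/K\rho$. Therefore $H_k(L(\om))$
vanishes for $k$ odd, while $H_{2j}(L(\om))$ has dimension at most $1$ for
$j$ even, and at most $2$ for $j$ odd. The derivations $\kappa_j$ and
$\phi_j$ show that these bounds are already attained at $p=0$.
\end{proof}

\section{Semisimple theories}

We now combine the results of the last two sections.

\begin{proposition} \label{topological}
The conclusions of Proposition \ref{one} hold for a semisimple topological
theory of any rank.
\end{proposition}
\begin{proof}
Such a theory is a direct sum of theories of rank one, and we argue by
induction on the rank, using \eqref{mixed}. Exactness for $p>0$ follows from
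Propositions \ref{mixed-exact} and \ref{one}. By the proof of Proposition
\ref{mixed-exact}, after subtracting a suitable $\phi_{A,j}$ from a
derivation, we may assume that it vanishes on mixed graphs. It is then a sum
of derivations of the two summands.
\end{proof}

\subsection{Proof of Theorem \ref{vanishing}}
Let $x\in L_p(\Om)$ be a cycle, with $p>0$. Its term of highest weight is a
cycle for $d_\om$, and so equals $d_\om y$ for some $y$ of the same weight.
The cycle $x-d_\Om y$ has lower weight, and by induction, $x$ is a
boundary. \qed

\subsection{Proof of Theorem \ref{formality}}
Let $\widetilde\Om$ be a homotopy theory with underlying theory $\Om$. We
first associate a homotopy to each odd linear form $\beta$ on the generators
\eqref{generators}. It has the form $\Om_s+ds\,\beta_s$, where $\Om_s$ is an
algebra homomorphism, and $\beta_s$ is the derivation along $\Om_s$ which
agrees with $\beta$ on generators. We define $\Om_s$ on generators by
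\begin{equation} \label{flow}
\Om_s(x) = \widetilde\Om(x)+\int_0^s\beta_u(dx)\,du .
\end{equation}
Since $dx$ involves only graphs with fewer edges than $x$, this is a
recursive definition, and $\Om_s(x)$ is a polynomial in $s$. Suppose that
$\Om_s+ds\,\beta_s$ commutes with the differentials on the subalgebra
generated by graphs with fewer edges than $x$. Then $\Om_s(dx)$ has
derivative $\beta_s(d^2x)=0$ and vanishes at $s=0$, so it is zero. Together
with \eqref{flow}, this proves by induction that we have a homotopy.

Let $J$ be $L(\Om)$ in case (1) of the theorem, and $L^\mix(\Om)$ in case
(2). In either case, $J$ is exact at $J_p$ for $p>0$. We choose the
components $\beta^p$ of $\beta$ on graphs with $p$ edges one after the other,
in such a way that $\Om_1$ vanishes on $J_p$ for all $p>0$.

By \eqref{flow}, the values of $\Om_1$ on graphs with $p$ edges depend only
on $\beta^0,\dots,\beta^{p-1}$. If $x$ has $p$ edges, a term of $dx$ which
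contains a generator with $p-1$ edges has no edges in its other factor, and
$\Om_s=\Om$ on that factor. Hence adding $\gamma$ to $\beta^{p-1}$ adds
$\gamma(d_\Om x)$ to $\Om_1(x)$.

Suppose that $\Om_1$ vanishes on $J_1,\dots,J_{p-1}$, and let
$x\in J_{p+1}$. When a separating edge of $x$ is cut, at least one of the two
resulting graphs lies in $J$; in case (2), this is because the two new legs
lie in the same summand of $V$. If both graphs have edges, then each has at
most $p-1$, and $\Om_1$ vanishes on their product. The equation $\Om_1(dx)=0$
thus reduces to $\Om_1(d_\Om x)=0$.

By exactness, the restriction of $\Om_1$ to $J_p$ equals $\gamma\circ d_\Om$
for an odd linear form $\gamma$ on $J_{p-1}$. Extending $\gamma$ by zero and
subtracting it from $\beta^{p-1}$ completes the induction.

In case (1), we obtain $\Om_1=\Om$. In case (2), the homotopy theory $\Om_1$
vanishes on every mixed graph. Its restrictions to the graphs decorated by
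$V'$ and by $V''$ are then homotopy theories, and it is their direct
sum. \qed

\section{Theories of bounded genus}

A theory defined for $g\le G$ consists of classes $\Om_{g,n}$, for $g\le G$
and $n\ge1$, which satisfy the axioms for all gluing maps into these moduli
spaces. Its degree $0$ part is determined by $\Om_{0,3}$, and so extends to a
topological theory $\om$ in all genera. The graphs of genus at most $G$ span
a subcomplex $L^{\le G}(\om)\subset L(\om)$, which governs the deformations
of $\om$ in this range.

\begin{lemma} \label{range}
The map $H_k(L^{\le G}(\om))\to H_k(L(\om))$ is an isomorphism for $k\le2G$.
\end{lemma}
\begin{proof}
Filter the quotient complex by genus, and then by the number of legs. The
associated graded complex is the sum of the complexes
$\BB\sH\lp g,n\rp\otimes_{\SS_n}V^{\otimes n}$ with $g>G$. By \ref{GNPR},
Lemma \ref{bar} and \eqref{vcd}, these have no homology in degrees less than
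$2G+2$.
\end{proof}

\subsection{Proof of Theorem \ref{truncated}}
Let $0<k\le2G$. Suppose that $\Om$ agrees in cohomological degrees less than
$k$ with a theory $\Om'$ obtained from $\om$ by $R$-matrices and
translations; to begin with, we take $k=1$ and $\Om'=\om$.

The part of $\Om-\Om'$ of degree $k$ satisfies the linearized gluing axioms
at $\om$. In other words, it is a cocycle on $L^{\le G}(\om)$ of weight $k$
with $p=0$. By Lemma \ref{range} and Proposition \ref{topological}, it
vanishes if $k$ is odd, and is the restriction of some
$\tau_{t,j}+\phi_{A,j}$ if $k=2j$.

In the latter case, act on $\Om'$ by the translation $tz^{j+1}$ and by the
$R$-matrix whose inverse is $\exp(Az^j)$, in the conventions of
\cite[Section 2]{PPZ}. This leaves $\Om'$ unchanged in degrees less than $k$,
and adds $\tau_{t,j}+\phi_{A,j}$ in degree $k$. The theorem follows by
induction on $k$. \qed

\end{document}
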